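\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\fh{{\mathfrak h}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\Inf{{\rm Inf}}
\def\sym{{\rm sym}}
\def\tr{{\rm Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\parskip=8pt

\title[Representations and actions of groups of measurable maps]
{On the unitary representations and ergodic actions of groups of
measurable maps via Wiener chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ergodic probability preserving actions of the group
$L^0(\mu,K)$ of measurable maps into a compact metrizable group $K$.
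Each is the quotient of a Gaussian action by a compact group of linear
symmetries, and these data are unique. We also determine all continuous
unitary representations of $L^0(\mu,G)$, for every second countable locally
compact group $G$, and show that the Gaussian description of the actions
fails whenever $G$ is not compact.
\end{abstract}

\maketitle

\section{Introduction}

The group $L^0(\mu,G)$ consists of the measurable maps from a non-atomic
probability space into a group $G$, with pointwise multiplication and the
topology of convergence in measure. For compact $G$, it is one of the basic
examples of a L\'evy group \cite{Gl}. Glasner, Tsirelson and Weiss \cite{GTW}
showed that a L\'evy group has no non-trivial probability preserving action by
point transformations. It may nevertheless act on a measure algebra, and
Gaussian processes supply the standard examples \cite{GTW,GW}.
In this paper, we prove that for compact $G$ there are, up to compact
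quotients, no other ergodic examples, and we solve the isomorphism problem for
these actions.

A Gaussian action is determined by an orthogonal representation. Our second
goal is therefore to find all continuous unitary representations of
$L^0(\mu,G)$. We do so for every second countable locally compact group $G$.

Representations of groups of maps were constructed from continuous tensor
products by Araki \cite{Ar} and by Vershik, Gelfand and Graev \cite{VGG}.
The work closest to ours is that of Solecki, for the circle group $\T$.
In \cite{So1}, he classified the unitary representations of $L^0(\mu,\T)$.
In \cite{So2}, he found a spectral condition satisfied by all representations
that come from ergodic actions. He deduced that the closed group generated by a
generic measure preserving transformation is not isomorphic to $L^0(\mu,\T)$,
answering a question of Glasner and Weiss. To our knowledge, the classification
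of the actions themselves has remained open even for $G=\T$, as has that of the
representations for non-abelian $G$.

Our theorem on actions is a representation theorem of de Finetti type. Its
models are the descriptions of rotatable arrays by Gaussian polynomials, due to
Aldous \cite{Al} and Kallenberg \cite{Ka}, and of unitarily invariant infinite
random matrices \cite{OV}. Those results concern specified tensor
representations of groups that permute the indices. Here the action is
arbitrary, and the group does not move the points of the base space.

Our proofs draw on several known ideas. The random closed set in Section
\ref{sec-rep} is modeled on Tsirelson's spectral sets \cite{Ts}. We approximate
an action by typical orbits of compact subgroups, as in Vershik's ergodic
method \cite{Ve,OV}, and then apply the invariance principle of \cite{Ro,MOO}.
The decomposition of Gaussian polynomials into nearly Gaussian pieces goes back
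to Kane \cite{Kane} and to De and Servedio \cite{DS}; see also the description
of limit laws of polynomials by Herry, Malicet and Poly \cite{HMP}. We need a
decomposition that is equivariant and preserves the continuity of the action,
and we obtain it in an ultraproduct, as was done for hypergraphs in \cite{ES}.
The passage from joinings to compact quotients follows Veech \cite{Vee} and
del Junco and Rudolph \cite{JR}. For Gaussian automorphisms whose ergodic
self-joinings are all Gaussian, it was carried out by Lema\'nczyk, Parreau and
Thouvenot \cite{LPT}.

\subsection{Definition of the groups and their actions}

All non-atomic standard probability spaces are isomorphic, so we take
$X=\{0,1\}^\N$ with the coin tossing measure $\mu$ and the lexicographic order.
Let $\cP_n$ be the partition into cylinders of length $n$, which we call
{\em cells}. For a second countable locally compact group $G$, we write
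\[
  \cG:=L^0(\mu,G).
\]
This is a Polish group \cite{Mo}. A basis at the identity is given by the sets
of $g$ with $\mu(g\notin O)<\delta$, where $\delta>0$ and $O$ is a neighborhood
of $e\in G$.

For a clopen set $A\subset X$, let $\cG_A$ be the normal subgroup of maps equal
to $e$ outside $A$. For $h\in G$, let $h^A\in\cG_A$ be equal to $h$ on $A$.
The groups $G_n:=G^{\cP_n}$ of step functions increase, and their union is dense.
We fix a countable dense subgroup $\Lambda\subset\bigcup_nG_n$.
Polish groups are complete in their two-sided uniformity, so every continuous
homomorphism from $\Lambda$ to a Polish group extends continuously to $\cG$.

All representations are strongly continuous and act on separable Hilbert
spaces. An {\em action} of $\cG$, also called a Boolean action, is a continuous
homomorphism into the automorphism group of the measure algebra of a standard
probability space $(\Omega,\PP)$. It defines a representation $U$ on
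$L^2(\Omega)$, and is {\em ergodic} if only the constants are fixed.
We call $\Omega$ a {\em factor} of $\Omega'$ if its measure algebra is embedded
equivariantly into that of $\Omega'$, and write
$\iota:L^2(\Omega)\to L^2(\Omega')$ for the induced isometry.
A {\em joining} of two actions is an action that is generated by copies of
them as factors.

\subsection{Gaussian actions}

We refer to \cite{Ja,NP} for the following facts. For a real Hilbert space $H$,
let $\Gamma(H)$ be a probability space generated by a centered Gaussian process
$W$ with $\E\,W(a)W(b)=\langle a,b\rangle$ for $a,b\in H$. Every real
$F\in L^2(\Gamma(H))$ has an orthogonal expansion
\[
  F=\sum_{m\ge0}I_m(F_m),\qquad \|I_m(F_m)\|^2=m!\,\|F_m\|^2,
\]
with $F_m$ in the symmetric tensor power $H^{\odot m}$. On the range of $I_m$,
the $L^p$ norms with $2\le p<\infty$ are equivalent, with constants depending
only on $m$ and $p$. Moreover,
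\begin{equation}\label{eq-product}
  I_r(a)I_s(b)=\sum_{j=0}^{\min(r,s)}j!\binom rj\binom sj
  I_{r+s-2j}\big(\sym(a\otimes_jb)\big),
\end{equation}
where $\otimes_j$ is the contraction of $j$ pairs of indices.

For an operator $u:H\to H'$ with $\|u\|\le1$, let
$\Gamma(u)F:=\sum_mI_m(u^{\otimes m}F_m)$. If $W$ and $W'$ are jointly Gaussian
with $\E\,W(a)W'(b)=\langle ua,b\rangle$, then $\Gamma(u)F$ is the conditional
expectation of $F$ given $W'$.

If $u$ is orthogonal, $\Gamma(u)$ comes from an automorphism of $\Gamma(H)$.
An orthogonal representation of $\cG$ on $H$ thus defines the {\em Gaussian
action} $\Gamma(H)$. If $L\subset O(H)$ is a strongly compact group commuting
with $\cG$, we write $\Gamma(H)/L$ for the factor formed by the $L$-invariant
sets.

\subsection{Limit theorems for polynomials}
\label{ssec-limit}

Let $K$ be a compact metrizable group with its Haar probability measure, and
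let $L^2_0(K)$ be the space of real square integrable functions of mean zero.
In the real space $L^2(K_n)$, we have the orthogonal decomposition
\begin{equation}\label{eq-hoeffding}
  L^2(K_n)=\bigoplus_{J\subset\cP_n}\ \bigotimes_{A\in J}L^2_0(K),
\end{equation}
and we call $|J|$ the degree of a summand. We set
\[
  \fh_n:=\bigoplus_{A\in\cP_n}L^2_0(K),\qquad
  \Theta_n\Big(\prod_{A\in J}v_A(g_A)\Big):=\prod_{A\in J}W(v_A),
\]
where on the right, $v_A$ is placed in the summand of $\fh_n$ indexed by $A$.
Then $\Theta_n:L^2(K_n)\to L^2(\Gamma(\fh_n))$ is an isometry that sends degree
$k$ into the range of $I_k$. It is equivariant when $K_n$ acts on $L^2(K_n)$ and
on $\fh_n$ by left translations. For a union $B$ of cells of $\cP_n$, let
\[
  \Inf_B(p):=\Big\|p-\int p\prod_{A\subset B}dg_A\Big\|^2 .
\]
This quantity increases with $B$.

A {\em coefficient space} is the real span $\cE\subset C(K)$ of the constants
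and the matrix coefficients of a finite dimensional real representation of $K$.
It is invariant under translations and inversion. We write $q_{B,\cE}$ for the
orthogonal projection of $\fh_n$ onto
$\bigoplus_{A\not\subset B}(\cE\cap L^2_0(K))$. It commutes with $K_n$.

\begin{theorem}[Invariance principle, \cite{Ro,MOO}]\label{thm-inv}
Fix $k$ and $\cE$. Let $p_n\in\cE^{\otimes\cP_n}$ be bounded in $L^2$ and of
degree at most $k$, and assume that $\max_{A\in\cP_n}\Inf_A(p_n)\to0$. Then
\[
  \int e^{ip_n}\,dg-\E\,e^{i\Theta_np_n}\to0 .
\]
\end{theorem}

This is a case of \cite[Theorem 3.18]{MOO}. Its hypercontractivity hypothesis
holds because the $L^2$ and $L^3$ norms are equivalent on $\cE$.

\begin{theorem}[Nualart--Peccati, Peccati--Tudor, \cite{NuP,PT,NP}]
\label{thm-fourth}
Fix $k_1,\dots,k_l\ge1$. Let $f_{n,j}\in\fh_n^{\odot k_j}$, and assume that the
covariances of the variables $I_{k_j}(f_{n,j})$ converge as $n\to\infty$.
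The following are equivalent, where Gaussian laws may be degenerate:
\begin{itemize}
\item[(i)] $\|f_{n,j}\otimes_rf_{n,j}\|\to0$ for all $j$ and all $1\le r<k_j$.
\item[(ii)] Each $I_{k_j}(f_{n,j})$ converges in law to a Gaussian variable.
\item[(iii)] The vector $(I_{k_j}(f_{n,j}))_{j\le l}$ converges in law to a
Gaussian vector.
\end{itemize}
\end{theorem}

\section{Statement of main results}

We begin with the representations, since they are the data from which the
actions are built.

\subsection{Unitary representations}

For $k\ge1$, let $X_k:=\{x\in X^k\,|\,x_1<\dots<x_k\}$. We identify it with the
set of $k$-element subsets of $X$, and put $X_0:=\{\emptyset\}$.
A representation of $G^k$ is {\em essential} if none of the $k$ factors $G$
fixes a non-zero vector. We consider the following data, for each $k\ge0$:
\begin{itemize}
\item a finite, possibly zero, Borel measure $\nu_k$ on $X_k$ whose $k$
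marginals are absolutely continuous with respect to $\mu$;
\item a $\nu_k$-measurable field $(\pi_x)_{x\in X_k}$ of non-zero essential
unitary representations of $G^k$.
\end{itemize}
The measure $\nu_k$ itself may be singular with respect to $\mu^{\otimes k}$.

\begin{theorem}\label{thm-main-1}
Let $G$ be a second countable locally compact group. For any such data,
\begin{equation}\label{eq-model}
  U(g)=\bigoplus_{k\ge0}\int^\oplus_{X_k}
  \pi_x\big(g(x_1),\dots,g(x_k)\big)\,d\nu_k(x)
\end{equation}
defines a unitary representation of $L^0(\mu,G)$, and every unitary
representation is equivalent to one of this form. Two of them are equivalent if
and only if, for every $k$, the measures are equivalent and the fibre
representations are equivalent almost everywhere.
\end{theorem}

For $G=\T$, decomposing $\pi_x$ into characters gives the description found in
\cite{So1}.

\subsection{Ergodic actions}

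By a {\em Gaussian pair} $(H,L)$ we mean an orthogonal representation of $\cG$
on $H$ without non-zero fixed vectors, together with a strongly compact group
$L\subset O(H)$ commuting with it. Two pairs are {\em equivalent} if there is an
equivariant orthogonal isomorphism $u:H\to H'$ with $uLu^{-1}=L'$.

\begin{theorem}\label{thm-main-2}
Let $G$ be a second countable locally compact group, and $\cG=L^0(\mu,G)$.
\begin{itemize}
\item Assume that $G$ is compact. Then
\[
  (H,L)\longmapsto\Gamma(H)/L
\]
is a bijection from the equivalence classes of Gaussian pairs onto the
isomorphism classes of ergodic actions of $\cG$. Moreover, in every ergodic
joining of two Gaussian actions of $\cG$, the two Gaussian processes are jointly
Gaussian.
\item Assume that $G$ is not compact. Then $\cG$ has an ergodic action that is
not a factor of any Gaussian action.
\end{itemize}
\end{theorem}

\subsection{Remarks}
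Let $G$ be compact.
\begin{itemize}
\item The group $L$ cannot be omitted. For $G=\T$, let $\cG$ act on complex
white noise $\psi$ by $\psi(x)\mapsto g(x)\psi(x)$. The factor generated by
$\psi(x)\overline{\psi(y)}$ is the quotient by the constant phases. By
uniqueness, it is not isomorphic to a Gaussian action.
\item The theorem shows that two ergodic Gaussian actions of $\cG$ are
isomorphic only if the underlying orthogonal representations are equivalent.
\item Section \ref{ssec-quot} also determines all factors of an ergodic
Gaussian action $\Gamma(H)$. They are the $\Gamma(H')/L$, where $H'\subset H$ is
a closed invariant subspace and $(H',L)$ is a Gaussian pair.
\end{itemize}

\section{Proof of Theorem \ref{thm-main-1}}
\label{sec-rep}

The condition on the marginals ensures that \eqref{eq-model} depends only on
the class of $g$ modulo null sets. If $g_j\to g$ in measure, every subsequence
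has a further subsequence that converges $\mu$-almost everywhere. Along it,
$U(g_j)\to U(g)$ strongly, by dominated convergence. Hence \eqref{eq-model} is a
representation.

\subsection{The spectral measure}

Let now $U$ be any unitary representation of $\cG$ on $\cH$. For clopen $A$, let
$P_A$ be the projection onto the vectors fixed by $\cG_A$. Since $\cG_A$ is
normal, $P_A$ commutes with $U(\cG)$, and hence with every $P_B$. Since
$\cG_{A\cup B}=\cG_A\cG_B$, we have $P_AP_B=P_{A\cup B}$.

The vector $P_A\xi$ is the element of least norm in the closed convex hull of
$U(\cG_A)\xi$. Every neighborhood of the identity contains $\cG_A$ once $\mu(A)$
is small enough. Therefore,
\begin{equation}\label{eq-small}
  \e_\xi(\delta):=\sup_{\mu(A)\le\delta}\|(1-P_A)\xi\|^2\to0
  \qquad(\delta\to0).
\end{equation}

The projections $1-P_A$, with $A$ a cell, have a joint spectral measure $E$ on
the space of markings of all cells by $0$ and $1$. By the relation
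$P_AP_B=P_{A\cup B}$, it is carried by the markings in which a cell is marked $1$
if and only if at least one of its two halves is. Such a marking is the list of
cells meeting a unique closed set $S\subset X$. Thus $E$ is a spectral measure on
the closed subsets of $X$ that commutes with $U(\cG)$, and
\begin{equation}\label{eq-E}
  P_A=E\big(\{S\,|\,S\cap A=\emptyset\}\big)\qquad\text{for all clopen }A.
\end{equation}
We write $E_\xi:=\langle\xi,E(\cdot)\xi\rangle$.

\begin{lemma}\label{lm-finite}
The measure $E$ is carried by the finite sets. For every $\xi$ and $k$, the
marginals of the restriction of $E_\xi$ to $X_k$ are absolutely continuous.
\end{lemma}

\begin{proof}
Let $\|\xi\|=1$ and $0<t<1/2$. Form a random set $A$ by keeping each cell of
$\cP_n$ independently with probability $t$. If $N_n(S)$ is the number of cells
of $\cP_n$ meeting $S$, averaging \eqref{eq-E} over $A$ gives
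\[
  \int(1-t)^{N_n(S)}\,dE_\xi(S)\ \ge\
  \big(1-\e_\xi(2t)\big)\,{\rm Prob}\big(\mu(A)\le2t\big).
\]
As $n\to\infty$, the last probability tends to $1$, and $N_n(S)$ increases to
$|S|$. Hence $E_\xi(|S|<\infty)\ge1-\e_\xi(2t)$, and we let $t\to0$.

A null set is contained in an open set $O$ with $\mu(O)\le\delta$. Since $O$ is
an increasing union of clopen sets, $E_\xi(S\cap O\ne\emptyset)\le\e_\xi(\delta)$.
The second claim follows from \eqref{eq-small}.
\end{proof}

\subsection{Construction of the fibres}

Put $\cH_k:=E(X_k)\cH$, so that $\cH=\bigoplus_k\cH_k$ and $\cH_0$ is the space of
fixed vectors. Fix $k\ge1$. Let $\nu_k$ be a finite measure with the same null
sets as $E$ on $X_k$. Its marginals are absolutely continuous by Lemma
\ref{lm-finite}.

A {\em box} of level $n$ is a set $R=A_1\times\dots\times A_k$, with
$A_1<\dots<A_k$ in $\cP_n$. Boxes cover $X_k$, and any two are nested or disjoint.
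The maximal boxes therefore form a countable partition of $X_k$. For each
maximal box $R$, we define
\[
  \pi^{(k)}(h_1,\dots,h_k):=U\big(h_1^{A_1}\cdots h_k^{A_k}\big)
  \qquad\text{on }E(R)\cH .
\]
This gives a representation of $G^k$ on $\cH_k$ that commutes with $E$.
Since $G^k$ is second countable and locally compact, it disintegrates over the
commutative algebra generated by $E$:
\[
  \pi^{(k)}=\int^\oplus\pi_x\,d\nu_k(x).
\]
The fibres are non-zero, and unique up to equivalence almost everywhere; see
\cite[Chapters 8 and 18]{Di}.

Let $R'=A_1'\times\dots\times A_k'$ be any box. By \eqref{eq-E}, the maps
supported outside $\bigcup_jA_j'$ act trivially on $E(R')\cH$. Consequently,
\begin{equation}\label{eq-box}
  U(g)=\pi^{(k)}(h_1,\dots,h_k)\quad\text{on }E(R')\cH,
  \qquad\text{if }g=h_j\text{ on }A_j'\text{ for all }j.
\end{equation}
If $g\in G_n$, this applies to all boxes of level at least $n$, and these cover
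$X_k$. Hence \eqref{eq-model} holds for step functions. The continuity argument
at the beginning of this section did not use that the fibres are essential, so
\eqref{eq-model} holds for all $g$.

Suppose that the $j$-th factor of $G^k$ fixes a vector $\xi\in E(R)\cH$, for a
maximal box $R$. Then it fixes almost every fibre of $\xi$. By \eqref{eq-model},
$\xi$ is fixed by $\cG_{A_j}$. But $P_{A_j}E(R)=0$, so $\xi=0$. It follows that
almost every $\pi_x$ is essential.

\subsection{Uniqueness}

Let $U$ be given by \eqref{eq-model}, and let $A$ be clopen. Vectors supported
on the configurations that miss $A$ are fixed by $\cG_A$. Conversely, let $\xi$
be fixed by $\cG_A$. For almost every $x$, the fibre $\xi(x)$ is then fixed by
$h^{A'}$ for all cells $A'\subset A$ and all $h$ in a countable dense subset of
$G$. If $x$ meets $A$, some such $A'$ contains exactly one point of $x$. As
$\pi_x$ is essential, $\xi(x)=0$.

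Thus $E$ is the diagonal spectral measure of \eqref{eq-model}, and by
\eqref{eq-box}, $\pi^{(k)}$ is the direct integral of the given fibres. The
representation therefore determines the class of $\nu_k$ and almost all fibres
up to equivalence. Conversely, almost everywhere equivalent fields are related
by a measurable field of unitaries \cite[Chapter 8]{Di}, which intertwines the
representations \eqref{eq-model}. Theorem \ref{thm-main-1} is proved. \qed

\subsection{Degree and elementary vectors}
\label{ssec-degree}

We say that the vectors in $\cH_k$ have {\em degree} $k$. Bounded intertwiners
respect the projections $P_A$, and hence $E$, the degree and $\pi^{(k)}$.
We apply these notions to real representations by complexifying. Three
consequences will be used below.

First, finite dimensional representations of $\cG$ are trivial, because $\nu_k$
has no atoms for $k\ge1$.

Second, degrees add under tensor products. Indeed, two configurations are
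disjoint for almost every pair with respect to $\nu_k\otimes\nu_l'$, since the
marginals have no atoms. Splitting according to their order, we write the tensor
product as a finite sum of terms \eqref{eq-model} with $k+l$ points. In
particular, if $H$ has no non-zero fixed vectors, then $H^{\odot m}$ contains only
degrees $\ge m$, and $\Gamma(H)$ is ergodic.

Third, let $G=K$ be compact. We call a real vector {\em elementary} if it has a
degree $k\ge1$ and lies in a finite sum of isotypic components of $\pi^{(k)}$.
By \eqref{eq-model}, the set of elementary vectors is $\cG$-invariant. By the
Peter--Weyl theorem, it spans a dense subspace of $\cH_0^\perp$. Equivariant
isometries preserve it.

\section{Proof of Theorem \ref{thm-main-2}}

Until Section \ref{ssec-noncompact}, $G=K$ is compact. We have just seen that
$\Gamma(H)/L$ is ergodic for every Gaussian pair. We now start from an arbitrary
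ergodic action on $(\Omega,\PP)$.

\subsection{Approximation by Gaussian polynomials}

\begin{lemma}\label{lm-approx}
Let $\cD\subset L^2(\Omega)$ be a countable $\Lambda$-invariant set of non-zero
elementary vectors. Along a subsequence of the integers $n$, one can assign to
each $\xi\in\cD$, of degree $k=k(\xi)$, a bounded sequence
$f_{n,\xi}\in\fh_n^{\odot k}$ with the following properties:
\begin{itemize}
\item[(a)] The finite dimensional laws of $(I_{k(\xi)}(f_{n,\xi}))_{\xi\in\cD}$
converge to those of $(\xi)_{\xi\in\cD}$.
\item[(b)] $f_{n,U(h)\xi}=h^{\otimes k}f_{n,\xi}$ for $h\in\Lambda\cap K_n$.
\item[(c)] For each $\xi$, there is a coefficient space $\cE$ such that
\[
  \limsup_n\|(1-q_{B,\cE}^{\otimes k})f_{n,\xi}\|\le\|(1-P_B)\xi\|
  \qquad\text{for all clopen }B.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi\in\cD$ have degree $k$. For a cell $A$, the operator $U(h^A)$ acts in
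the fibre over $x$ through the diagonal copy of $K$ in those coordinates $j$ for
which $x_j\in A$. On the isotypic components containing $\xi$, the representation
$h\mapsto U(h^A)$ therefore involves only constituents of tensor products of at
most $k$ members of a fixed finite set of irreducible representations. Hence
there is a coefficient space $\cE$, independent of $n$, such that
\[
  U(g^{-1})\xi=\sum_\beta e_\beta(g)\,\xi_\beta,\qquad g\in K_n,
\]
is a finite sum with $e_\beta\in\cE^{\otimes\cP_n}$ and $\xi_\beta\in L^2(\Omega)$.
For almost every $\omega\in\Omega$, we define
\[
  p^\omega_{n,\xi}:=\sum_\beta\xi_\beta(\omega)\,e_\beta\in\cE^{\otimes\cP_n}.
\]
The same definition applies to every vector in the finite dimensional span of
$U(K_n)\xi$. Almost surely,
\begin{equation}\label{eq-equiv}
  p^\omega_{n,U(h)\xi}(g)=p^\omega_{n,\xi}(h^{-1}g)
  \qquad\text{for all }h\in\Lambda\cap K_n .
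\end{equation}

Let $\Pi_n:=\int_{K_n}U(g)\,dg$ be the conditional expectation onto the
$K_n$-invariant functions. By ergodicity and the density of $\bigcup_nK_n$, these
projections decrease to the expectation $\E$. They are contractions on $L^1$, so
\begin{equation}\label{eq-ergodic}
  \Pi_nY_n\to\E\,Y\ \text{ in }L^1\qquad\text{whenever }Y_n\to Y\text{ in }L^1 .
\end{equation}
By Fubini's theorem, we have almost surely
\begin{equation}\label{eq-fubini}
  \int e^{i\sum_jt_jp^\omega_{n,\xi_j}}\,dg
  =\Pi_n\big(e^{i\sum_jt_j\xi_j}\big)(\omega),
  \qquad
  \|p^\omega_{n,\eta}\|^2=\Pi_n(\eta^2)(\omega).
\end{equation}

Integrating $p^\omega_{n,\xi}$ over $g_A$ replaces $\xi$ by $M_A\xi$, where
$M_A:=\int_KU(h^A)\,dh$. The component of $p^\omega_{n,\xi}$ indexed by $J$ in
\eqref{eq-hoeffding} thus corresponds to the vector
\[
  \prod_{A\in J}(1-M_A)\prod_{A\in\cP_n\setminus J}M_A\,\xi .
\]
In the fibre over $x$, we have $M_A=1$ if $A$ contains no point of $x$. Since
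$\pi_x$ is essential, $M_A=0$ if $A$ contains exactly one point. Hence
$p^\omega_{n,\xi}$ has degree at most $k$. Its part of degree less than $k$
corresponds to a vector whose squared norm is at most
\[
  E_\xi\big(\text{two points of }S\text{ lie in one cell of }\cP_n\big),
\]
and this tends to zero. Finally, for clopen $B$, the products of the $M_A$ over
the cells $A\subset B$ of $\cP_n$ converge strongly to $P_B$, because step
functions are dense in $\cG_B$.

By \eqref{eq-ergodic} and \eqref{eq-fubini}, the following limits therefore hold
in $L^1(\Omega)$:
\begin{itemize}
\item the joint characteristic functions of the $p^\omega_{n,\xi}$ tend to those
of the $\xi$ at all rational points;
\item $\|p^\omega_{n,\xi}\|^2\to\|\xi\|^2$, and the squared norm of the part of
degree less than $k(\xi)$ tends to zero;
\item $\Inf_B(p^\omega_{n,\xi})\to\|(1-P_B)\xi\|^2$ for all clopen $B$.
\end{itemize}
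These are countably many limits. We pass to a subsequence along which all of them
hold almost surely, and fix an $\omega$ for which they and \eqref{eq-equiv} hold.
Define $f_{n,\xi}$ by requiring that $I_k(f_{n,\xi})$ be the component of order
$k$ of $\Theta_np^\omega_{n,\xi}$. Then (b) follows from \eqref{eq-equiv}.

For $p\in\cE^{\otimes\cP_n}$, the function $\Gamma(q_{B,\cE})\Theta_np$ is the
image under $\Theta_n$ of the integral of $p$ over the coordinates in $B$. This
and the third limit give (c).

Since $\Inf_B$ increases with $B$, we have for every $m$
\[
  \limsup_n\max_{A\in\cP_n}\Inf_A(p^\omega_{n,\xi})
  \le\max_{B\in\cP_m}\|(1-P_B)\xi\|^2\le\e_\xi(2^{-m}).
\]
The left side thus vanishes. Theorem \ref{thm-inv} now applies to every finite
linear combination of the $p^\omega_{n,\xi}$. Together with the first two limits,
it shows that the characteristic functions in (a) converge at rational points.
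They are equicontinuous because the second moments are bounded, and (a) follows.
\end{proof}

\begin{lemma}\label{lm-joint}
In an ergodic joining of $\Gamma(H)$ and $\Gamma(H')$, the processes $W$ and $W'$
are jointly Gaussian.
\end{lemma}

\begin{proof}
By ergodicity, $H$ and $H'$ have no non-zero fixed vectors, so elementary vectors
span dense subspaces of both. Take finitely many non-zero ones. Their images
under $W$ and $W'$ are elementary vectors of the joining, each with a Gaussian
law. We apply Lemma \ref{lm-approx} to their $\Lambda$-orbits. The covariances of
the approximating variables converge, by (a) and the uniform bound on their
fourth moments. By (a), condition (ii) of Theorem \ref{thm-fourth} holds.
Condition (iii) and (a) then show that the chosen vectors are jointly Gaussian.
\end{proof}

\subsection{Construction of a Gaussian extension}

The polynomials in Lemma \ref{lm-approx} have order $k$, but their limits need not
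be measurable with respect to limits of linear functions. We therefore collect
the Gaussian variables that arise at every order.

\begin{lemma}\label{lm-ext}
Every ergodic action of $\cG$ is a factor of a Gaussian action $\Gamma(H)$, where
$H$ has no non-zero fixed vectors.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lm-approx} to a set $\cD$ that spans a dense subspace of the
functions of mean zero. Let $\cU$ be a free ultrafilter on the resulting
subsequence.

{\em Step 1: The ultraproduct.}
We realize $\Gamma(\fh_n)$ as a product of finite dimensional $K_n$-invariant
Gaussian spaces, so that $K_n$ acts on it by point transformations. Let
$\Omega_\cU$ be the ultraproduct of these probability spaces, with its Loeb
measure \cite{Lo,ES}. Each $h\in\Lambda$ belongs to $K_n$ for large $n$, so
$\Lambda$ acts on $\Omega_\cU$ and preserves the measure.

A bounded sequence $f=(f_n)$ with $f_n\in\fh_n^{\odot k}$ defines the random
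variable
\[
  I(f):=\lim_\cU I_k(f_n)
\]
on $\Omega_\cU$. All moments of $I_k(f_n)$ are bounded in $n$. Hence sums,
products, joint laws and moments pass to the limit. In particular,
$\|I(f)\|^2=k!\lim_\cU\|f_n\|^2$. Ultraproducts of Hilbert spaces are complete,
so the variables $I(f)$ of order $k$ form a closed subspace of
$L^2(\Omega_\cU)$.

{\em Step 2: Tight sequences.}
We call $f$ {\em tight} if, for every $\e>0$, there are $\delta>0$ and a
coefficient space $\cE$ such that
\begin{equation}\label{eq-tight}
  \lim_\cU\|(1-q_{B,\cE}^{\otimes k})f_n\|\le\e
  \qquad\text{for all clopen $B$ with }\mu(B)\le\delta .
\end{equation}
Enlarging $\cE$ preserves \eqref{eq-tight}, and $q_{B,\cE}$ commutes with $K_n$.
The variables $I(f)$ with $f$ tight of order $k$ therefore form a closed
$\Lambda$-invariant subspace $\cT_k$. By (c) and \eqref{eq-small}, the sequences
$f_\xi:=(f_{n,\xi})$ are tight.

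The action of $\Lambda$ on $\cT_k$ is strongly continuous. To see this, take
$\e,\delta,\cE$ as in \eqref{eq-tight}. Choose a neighborhood $O$ of $e\in K$
whose elements act on $\cE$ within $\e$ of the identity in operator norm.
If $h\in\Lambda$ and the clopen set $B=\{h\notin O\}$ has measure at most
$\delta$, then $h$ is within $\e$ of the identity on the range of $q_{B,\cE}$.
Hence
\[
  \lim_\cU\|h^{\otimes k}f_n-f_n\|\le2\e+k\e\lim_\cU\|f_n\| .
\]

For a projection $q$ and symmetric tensors $a,b$ of orders $r,s$, we have
\begin{equation}\label{eq-contr}
  \|(1-q^{\otimes(r+s-2j)})(a\otimes_jb)\|
  \le\|(1-q^{\otimes r})a\|\,\|b\|+\|a\|\,\|(1-q^{\otimes s})b\| .
\end{equation}
Indeed, the projection on the left is dominated by the sum of
$1-q^{\otimes(r-j)}$, acting on the free indices of $a$, and
$1-q^{\otimes(s-j)}$, acting on those of $b$. These are in turn dominated by
$1-q^{\otimes r}$ and $1-q^{\otimes s}$. If $j=s$, then $b$ has no free indices,
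and the second term in \eqref{eq-contr} can be dropped.

Thus all symmetrized products and contractions of two tight sequences are tight.
Moreover, contracting a tight sequence with all the indices of an
{\em arbitrary} bounded sequence gives a tight sequence.

{\em Step 3: The Gaussian variables.}
For $k\ge1$, let $\cN_k$ be the orthogonal complement in $\cT_k$ of the variables
\begin{equation}\label{eq-decomp}
  I\big(\sym(a\otimes b)\big),\qquad a,b\text{ tight of orders }r,\,k-r,
  \quad1\le r<k .
\end{equation}
It is $\Lambda$-invariant. We claim that
\begin{equation}\label{eq-claim}
  \lim_\cU\|f_n\otimes_rf_n\|=0\qquad\text{if }I(f)\in\cN_k,\quad1\le r<k .
\end{equation}
Regard $f_n$ as a Hilbert--Schmidt operator
$T_n:\fh_n^{\odot r}\to\fh_n^{\odot(k-r)}$, with operator norm $s_n$. Then
\[
  \|f_n\otimes_rf_n\|=\|T_nT_n^*\|_{\rm HS}\le s_n\|f_n\| .
\]
Suppose that $\lim_\cU s_n>0$. For $\cU$-almost all $n$, choose unit singular
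vectors with
\[
  b_n=s_n^{-1}T_na_n,\qquad a_n=s_n^{-1}T_n^*b_n .
\]
Each of the sequences $a$, $b$ is a contraction of $f$ with all the indices of a
bounded sequence. By Step 2, both are tight. But
$\langle f_n,\sym(a_n\otimes b_n)\rangle=s_n$, which contradicts
$I(f)\in\cN_k$. This proves \eqref{eq-claim}.

Let $\cN$ be the closed span of all the $\cN_k$. Given finitely many elements of
$\bigcup_k\cN_k$, choose a subsequence along which the covariances, contraction
norms and joint laws of their representatives converge to their limits along
$\cU$. By \eqref{eq-claim} and Theorem \ref{thm-fourth}, the elements are jointly
Gaussian. Hence $\cN$ is a centered Gaussian space, on which $\Lambda$ acts
orthogonally and strongly continuously.

{\em Step 4: Measurability.}
We show by induction on $k$ that every element of $\cT_k$ is measurable with
respect to the completed $\sigma$-algebra generated by $\cN$. The space $\cT_0$
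consists of the constants. For $k\ge1$, the space $\cT_k$ is the closed span of
$\cN_k$ and the variables \eqref{eq-decomp}. By \eqref{eq-product} and Step 2,
\[
  I\big(\sym(a\otimes b)\big)-I(a)I(b)\in\cT_0+\dots+\cT_{k-2}.
\]
Both $I(a)$ and $I(b)$ have order less than $k$, so the induction hypothesis
applies to them and to the right side.

Each $I(f_\xi)$ is therefore measurable with respect to countably many elements
of $\cN$. Let $H\subset\cN$ be the closed span of the $\Lambda$-orbits of all
these elements. It is separable, and by continuity the representation of
$\Lambda$ on $H$ extends to $\cG$. The $\sigma$-algebra generated by $H$, with its
action of $\Lambda$, is a copy of $\Gamma(H)$.

The set $\cD$ generates the measure algebra of $\Omega$. By (a), the map
$\xi\mapsto I(f_\xi)$ preserves joint laws, so it defines an embedding $\iota$ of
this algebra into that of $\Gamma(H)$. By (b), $\iota$ is $\Lambda$-equivariant.
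By continuity, it is $\cG$-equivariant.

{\em Step 5: Removal of the fixed vectors.}
Write $H=H_0\oplus H'$, where $H_0$ is the fixed subspace. Then
$\Gamma(H)=\Gamma(H_0)\times\Gamma(H')$, with trivial action on the first factor.
The isometry $\iota$ intertwines the projections onto the fixed vectors. By
ergodicity, $\iota F-\E F$ is therefore orthogonal to $L^2(\Gamma(H_0))$ for every
$F\in L^2(\Omega)$. In other words, the factor $\Omega$ is independent of
$\Gamma(H_0)$.

Take a countable $\Lambda$-invariant family of random variables $\xi$ generating
$\Omega$. For almost every $y\in\Gamma(H_0)$, the variables $(\iota\xi)(y,\cdot)$
on $\Gamma(H')$ have the same joint laws as the $\xi$, and transform in the same
way under $\Lambda$. Any such $y$ exhibits $\Omega$ as a factor of $\Gamma(H')$.
\end{proof}

\subsection{Identification of the compact group}
\label{ssec-quot}

Let $\iota:L^2(\Omega)\to L^2(\Gamma(H))$ be a factor, where $H$ has no non-zero
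fixed vectors. For real $F$ in the range of $\iota$ and $m\ge1$, we introduce the
one-particle density matrix
\[
  \gamma_{F,m}:=\tr_{2,\dots,m}\,|F_m\rangle\langle F_m| ,
\]
a non-negative trace class operator on $H$. The {\em support} of $\iota$ is the
closed span $H'$ of the ranges of these operators. It is $\cG$-invariant.
We have $F_m\in H'\otimes H^{\otimes(m-1)}$, and hence $F_m\in(H')^{\odot m}$ by
symmetry. Thus $\Omega$ is a factor of $\Gamma(H')$, and we may assume that
$\iota$ has {\em full support}, that is, $H'=H$.

\begin{lemma}\label{lm-lift}
Let $\iota$ and $\iota'$ exhibit $\Omega$ as a factor with full support of
$\Gamma(H)$ and of $\Gamma(H')$, where $H$ and $H'$ have no non-zero fixed
vectors. Then
\begin{equation}\label{eq-average}
  \iota'\iota^*=\int\Gamma(u_y)\,d\rho(y)
\end{equation}
weakly, for a probability measure $\rho$ and equivariant orthogonal isomorphisms
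$u_y:H\to H'$ with $\Gamma(u_y)\iota=\iota'$.
\end{lemma}

\begin{proof}
Choose point realizations of the actions of the countable group $\Lambda$. Let
$\lambda$ be the relatively independent joining over $\Omega$, defined by
\[
  \int F\otimes F'\,d\lambda=\langle\iota'\iota^*F,F'\rangle ,
\]
and let $\lambda=\int\lambda_y\,d\rho(y)$ be its ergodic decomposition under
$\Lambda$. Both marginals are ergodic, so almost every $\lambda_y$ has the same
marginals as $\lambda$. The action of $\Lambda$ on $L^2(\lambda_y)$ is continuous
on products $F\otimes F'$ of bounded functions, and these span a dense subspace.
It therefore extends to $\cG$, and $\lambda_y$ is an ergodic joining of the two
Gaussian actions.

By Lemma \ref{lm-joint}, the conditional expectation from the first factor to the
second under $\lambda_y$ is $\Gamma(u_y)$, for an equivariant operator $u_y$ of
norm at most one. This gives \eqref{eq-average}.

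For $\xi\in L^2(\Omega)$, we have $\iota\xi\otimes1=1\otimes\iota'\xi$
$\lambda$-almost surely. Using a countable dense set of $\xi$, we obtain
$\Gamma(u_y)\iota=\iota'$ and $\Gamma(u_y^*)\iota'=\iota$ for almost every $y$.
For $F$ in the range of $\iota$, it follows that
$\|u_y^{\otimes m}F_m\|=\|F_m\|$ for all $m$. Since $\|u_y\|\le1$, the norm is
also preserved when $u_y$ is applied to the first index only. This means that
\[
  \tr\big((1-u_y^*u_y)\gamma_{F,m}\big)=0 .
\]
Both operators are non-negative, so $u_y^*u_y=1$ on the range of $\gamma_{F,m}$.
By full support, $u_y^*u_y=1$. In the same way, $u_yu_y^*=1$.
\end{proof}

For a factor $\iota$ with full support, we define
\[
  L(\iota):=\{u\in O(H)\,|\,u\text{ commutes with }\cG,\ \Gamma(u)\iota=\iota\}.
\]
This is a closed subgroup of $O(H)$, and it commutes with every $\gamma_{F,m}$.
The eigenspaces of these operators for non-zero eigenvalues are finite
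dimensional, and they span a dense subspace of $H$. Thus $H$ is an orthogonal sum
of finite dimensional $L(\iota)$-invariant subspaces, and $L(\iota)$ is compact.

We apply Lemma \ref{lm-lift} with $\iota'=\iota$. Then $u_y\in L(\iota)$, so
\eqref{eq-average} gives $\iota\iota^*F=F$ for every $L(\iota)$-invariant $F$.
The range of $\iota$ is therefore exactly the space of $L(\iota)$-invariant
functions, and
\[
  \Omega\cong\Gamma(H)/L(\iota).
\]
Together with Lemma \ref{lm-ext}, this shows that every ergodic action comes from
a Gaussian pair.

\subsection{Uniqueness of the pair}

\begin{lemma}\label{lm-galois}
Let $(H,L)$ be a Gaussian pair, and let $\iota$ be the inclusion of the
$L$-invariant functions. Then $\iota$ has full support, and $L(\iota)=L$.
\end{lemma}

\begin{proof}
The space $H$ is a sum of finite dimensional $L$-invariant subspaces. If $(e_j)$
is an orthonormal basis of one of them, $F=I_2(\sum_je_j\otimes e_j)$ is
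$L$-invariant, and $\gamma_{F,2}$ is the projection onto that subspace. Hence
$\iota$ has full support, and $\widetilde L:=L(\iota)$ is a compact group
containing $L$.

Every non-zero isotypic component of $\widetilde L$ in $H$ is $\cG$-invariant and
has no non-zero fixed vectors. By Section \ref{ssec-degree}, it is infinite
dimensional. Thus, if $V\subset H$ is a finite dimensional
$\widetilde L$-invariant subspace, $H$ contains $m$ mutually orthogonal copies of
$V$, for any $m$. It follows that $V^{\otimes m}$ embeds
$\widetilde L$-equivariantly into $H^{\odot m}$. By the definition of
$\widetilde L$, every $L$-fixed vector of $V^{\otimes m}$ is then
$\widetilde L$-fixed.

The Haar measures of $L$ and $\widetilde L$ consequently give the same integral
to all matrix coefficients of all the $V^{\otimes m}$. By the Stone--Weierstrass
theorem, these span a dense subspace of $C(\widetilde L)$. The two measures
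coincide, and so do their supports.
\end{proof}

Equivalent pairs clearly give isomorphic actions. Conversely, suppose that
$\Gamma(H)/L$ and $\Gamma(H')/L'$ are both isomorphic to $\Omega$, with embeddings
$\iota$ and $\iota'$. By Lemmas \ref{lm-galois} and \ref{lm-lift}, there is an
equivariant orthogonal isomorphism $u$ with $\Gamma(u)\iota=\iota'$. Hence
\[
  uLu^{-1}=uL(\iota)u^{-1}=L(\iota')=L' .
\]
With Lemma \ref{lm-joint}, this proves all assertions for compact $G$.

\subsection{The case of non-compact $G$}
\label{ssec-noncompact}

Let $\Omega$ be the Poisson point process on $X\times G$ whose intensity is the
product of $\mu$ and a left Haar measure. An element $g\in\cG$ acts by
$(x,h)\mapsto(x,g(x)h)$, which preserves the intensity. The Wiener--It\^o
expansion \cite[Chapter 18]{LP} identifies $L^2(\Omega)$ equivariantly with
\[
  \bigoplus_{m\ge0}L^2(X\times G)^{\odot m}.
\]
The representation on $L^2(X\times G)$ has the form \eqref{eq-model} with $k=1$,
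$\nu_1=\mu$, and the regular representation in each fibre. The latter is
essential because $G$ is not compact. Hence the action is continuous, and it is
ergodic by Section \ref{ssec-degree}. If $C\subset G$ is compact and has positive
measure, the centered number $\xi$ of points in $X\times C$ has degree one, and
its law is not Gaussian.

Suppose that $\Omega$ is a factor of some $\Gamma(H)$. Step 5 in the proof of
Lemma \ref{lm-ext} did not use compactness, so we may assume that $H$ has no
non-zero fixed vectors. Then $H^{\odot m}$ contains only degrees $\ge m$, and every
real vector of degree one in $L^2(\Gamma(H))$ has the form $W(a)$. Thus
$\iota\xi$ is Gaussian, a contradiction. Theorem \ref{thm-main-2} is proved. \qed

\end{document}
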